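\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cl}{\mathrm{Cl}}

\title[Hyperelliptic curves over cyclotomic $\Z_p$-extensions]{Finiteness of points on hyperelliptic curves over cyclotomic $\Z_p$-extensions}
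\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Parshin and Zarhin conjectured that a curve of genus at least $2$ has finitely many points over the cyclotomic $\Z_p$-extension of a number field. We prove this, for every odd $p$ and every real abelian base field of odd conductor, for each hyperelliptic curve over $\Q$ with rational Weierstrass points, unless the pairing of its branch points given by the real locus agrees with a pairing determined by their $2$-adic positions. In genus $g$ the excluded curves have density at most $1/(2g+1)!!$. We also treat curves with non-real Weierstrass points. Finally, we give a criterion valid for all $p$ and all abelian base fields, which holds for a proportion of the curves with rational Weierstrass points that tends to $1$ with the genus. Nothing is assumed about the rank of the Jacobian, its modularity, or its reduction at odd primes.
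\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $K$ be a number field, and write $K_\infty=\bigcup_n K_n$ for the cyclotomic $\Z_p$-extension of $K$. Mazur \cite{Maz72} conjectured that the Mordell-Weil theorem persists over $K_\infty$, so that $A(K_\infty)$ is finitely generated for every abelian variety $A$ over $K$. The corresponding extension of Faltings' theorem \cite{Fal83} is the subject of this paper.

\begin{conjecture}[{Parshin-Zarhin \cite[p.~91]{ZP89}}]
If $X$ is a smooth projective curve of genus at least $2$ over $K$, then $X(K_\infty)$ is finite.
\end{conjecture}

Faltings' proof does not carry over: Siksek and Visser \cite{SV25} have shown that the finiteness theorems of Shafarevich and Siegel can both fail over $\Q_\infty$. The usual route is instead to prove Mazur's conjecture for a nonzero quotient of the Jacobian $J$ of $X$. For abelian $K$, the theorems of Kato \cite{Kat04}, Rohrlich \cite{Roh84} and Ribet \cite{Rib81} do this for all $p$ when the quotient is a factor of a modular Jacobian $J_1(N)$. A typical curve has no such quotient, and one is left with criteria to be checked separately for each $p$ and $K$. For instance, Mazur's control theorem applies when $J$ has good ordinary reduction above $p$ and finite $p^\infty$-Selmer group over $K$. See Ray \cite{Ray21} for the application to curves, and Lei and Ponsinet \cite{LP18} for criteria at supersingular primes.

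In this paper we prove the Parshin-Zarhin conjecture, for all odd $p$ at once, for most hyperelliptic curves over $\Q$ with rational Weierstrass points. We do not need to bound the rank of any quotient of $J$.

\subsection{$2$-descent along the cyclotomic tower}
Let $X$ be a hyperelliptic curve $y^2=f(x)$ of genus $g\geq 2$ over $\Q$. For distinct points $a,b,c,d$ of $\PP^1$, consider the cross-ratio
\begin{equation}\label{CrossRatio}
\mu(a,b;c,d)\coloneqq\frac{(d-a)(c-b)}{(d-b)(c-a)}=1+\frac{(b-a)(c-d)}{(d-b)(c-a)}.
\end{equation}
If these are four branch points of $X$, then each point of $X(K_\infty)$ gives a point on some quadratic twist of the Legendre curve with parameter $\mu$. Over a number field, this is the construction behind elliptic curve Chabauty \cite{FW99,Bru03}. Over $K_\infty$ it meets two obstacles. The unit group has infinite rank, so infinitely many twists could occur. Moreover, a twist need not be split by an abelian extension of $\Q$, so Kato's theorem need not apply to it.

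We overcome both by comparing two pairings of the branch points, one real and one $2$-adic. The real branch points cut $\PP^1(\R)$ into open arcs, and we call such an arc a \emph{gap} if no real point of $X$ lies above it. Distinct gaps have distinct endpoints.

\begin{introtheorem}[Theorem \ref{RealCase} and Corollary \ref{OddDisc}]\label{ThmA}
Suppose that one of the following holds.
\begin{itemize}
\item[(1)] $X$ has two gaps with rational endpoints $\{a,b\}$ and $\{c,d\}$, and $\mu(a,b;c,d)$ is not a $2$-adic unit.
\item[(2)] $f$ is divisible by a monic polynomial in $\Z[x]$ with odd discriminant, abelian splitting field, and at least four non-real roots.
\end{itemize}
Then $X(K_\infty)$ is finite for every odd prime $p$ and every real abelian field $K$ of odd conductor.
\end{introtheorem}

The restrictions on $p$ and $K$ can be lifted under a different hypothesis. Call a pair $\{a,b\}$ of rational branch points \emph{tight} if the other $2g$ branch points, viewed in $\PP^1(\overline{\Q}_2)$, have a Galois-stable partition into pairs $\{c,d\}$ with $\mu(a,b;c,d)\equiv 1\pmod{16}$. Dokchitser and Morgan \cite{DM23} show that the branch points of a curve with good ordinary reduction at $2$ fall into pairs satisfying these congruences, but tightness does not require good reduction.

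\begin{introtheorem}[Theorem \ref{TightCase}]\label{ThmB}
Suppose that $X$ has disjoint tight pairs $\{a,b\}$ and $\{c,d\}$ for which $\mu(a,b;c,d)$ is negative and congruent to $1$ modulo $16$. Then $X(K_\infty)$ is finite for every prime $p$ and every abelian number field $K$.
\end{introtheorem}

To measure the reach of these criteria, take $\kappa\in\Q^\times$ and a tuple $\mathbf{a}$ of $2g+2$ distinct integers, and set
\[
X_{\kappa,\mathbf{a}}:\ y^2=\kappa\prod_{i=1}^{2g+2}(x-a_i).
\]
Every hyperelliptic curve over $\Q$ with rational Weierstrass points has this form. We order the tuples by $\max_i|a_i|$.

\begin{introtheorem}[Theorem \ref{Density}]\label{ThmC}
For each $\mathbf{a}$, Theorem \ref{ThmA} applies to $X_{\kappa,\mathbf{a}}$ either for all $\kappa>0$ or for all $\kappa<0$. For fixed $\kappa$, it applies to a set of tuples of lower density at least $1-1/(2g+1)!!$, and Theorem \ref{ThmB} applies to a set whose lower density tends to $1$ as $g\to\infty$.
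\end{introtheorem}

The first bound is $14/15$ in genus $2$ and $104/105$ in genus $3$. For a set of tuples of density $1$, the Jacobian of $X_{\kappa,\mathbf{a}}$ has geometric endomorphism ring $\Z$ \cite{Mor76,Mas96}, and so has no modular quotient. We stress that the conjecture remains open in general, and that our method leaves out one configuration even among the curves $X_{\kappa,\mathbf{a}}$ (see Example \ref{Excluded}).

The global input to the descent is the boundedness of the $2$-ranks of class groups in the tower, due to Washington \cite{Was78} for odd $p$ and to Ferrero and Washington \cite{FeW79} for $p=2$. Bounds for Selmer groups in terms of class groups are classical; see \cite{BK77,Ces15}. The idea of playing the real condition in an isogeny descent against the $\ell$-adic one comes from the work of Greenberg \cite[\S5]{Gre99} and Greenberg and Vatsal \cite{GV00} on $\mu$-invariants at ordinary primes. Here we apply it both to the covers of $X$ and to the resulting elliptic curves. For Theorem \ref{ThmA} we need it for curves that may be additive and potentially supersingular at $2$, twisted by classes over which we have no $2$-adic control. This is supplied by Lemma \ref{LocalUnram}.

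Section \ref{SectionPrelim} bounds sets of square classes, globally and at $2$. Section \ref{SectionDescent} deduces finite generation for the relevant twists of Legendre curves. Theorems \ref{ThmA} and \ref{ThmB} are proved in Section \ref{SectionCriteria}, and Section \ref{SectionExamples} contains the density estimates and some examples.

\subsection{Notation and conventions}
The prime $p$ is fixed throughout. For a number field $F$, we write $F_n$ for the layers of its cyclotomic $\Z_p$-extension $F_\infty$. Only finitely many places of $F_\infty$ lie above each rational prime, and $F_\infty/F$ is unramified outside $p$. If $F$ is totally real, then so is $F_\infty$.

We denote by $\Cl^+(F)$ the narrow class group, and put $\rho(F)\coloneqq\dim_{\F_2}\Cl^+(F)/2$. The letter $S$ always stands for a finite set of rational primes containing $2$, and $s(F)$ is the number of places of $F$ above $S$. Define
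\[
F(S)\coloneqq\{u\in F^\times/F^{\times2}: v(u)\text{ is even for every finite place $v$ not above }S\}.
\]
For totally real $F$, the subgroup of totally positive classes is $F(S)^+$.

For a finite extension $k/\Q_2$ with ring of integers $\OO_k$, put
\[
G(k)\coloneqq k^\times/k^{\times2}(1+4\OO_k),
\]
and write $[u]$ for the class of $u$. Elements of $1+4\OO_k$ become squares in the unramified quadratic extension of $k$, so the kernel of $k^\times/k^{\times2}\to G(k)$ has order at most $2$. Congruences modulo powers of $2$ are taken in the ring of integers of $\overline{\Q}_2$. When $f$ has odd degree, $\infty$ counts as a branch point, and \eqref{CrossRatio} is extended to it in the usual way.

\section{Preliminaries on square classes}\label{SectionPrelim}

\subsection{Square classes in the cyclotomic tower}
The dimension of $F_n(S)$ grows linearly with $[F_n:\Q]$. This growth disappears once we impose triviality at all the real places, or at all the places above $2$. The following estimate is standard.

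\begin{lemma}\label{ClassGroup}
Let $F$ be a number field.
\begin{itemize}
\item[(1)] If $F$ is totally real, then $\rho(F)\leq\dim_{\F_2}F(S)^+\leq\rho(F)+s(F)$.
\item[(2)] The classes in $F(S)$ that are squares at all places above $2$ form a subgroup of dimension at most $\rho(F)+s(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V\subseteq F(S)$ be the subgroup of classes with even valuation at every finite place. It has codimension at most $s(F)$.

Suppose $F$ is totally real of degree $d$. The exact sequence
\[
0\longrightarrow\OO_F^\times/\OO_F^{\times2}\longrightarrow V\longrightarrow\Cl(F)[2]\longrightarrow0
\]
gives $\dim V=d+\dim\Cl(F)/2$. There is also an exact sequence
\[
V\xrightarrow{\ \mathrm{sgn}\ }\{\pm1\}^d\longrightarrow\Cl^+(F)/2\longrightarrow\Cl(F)/2\longrightarrow0,
\]
whose second map sends a vector of signs to the class of any principal ideal having a generator with those signs. Hence the kernel of $\mathrm{sgn}$ has dimension $\rho(F)$, which proves (1).

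If $u\in V$ is a square at all places above $2$, then $F(\sqrt u)/F$ is unramified at every finite place. By class field theory there are at most $2^{\rho(F)}$ such classes, which proves (2).
\end{proof}

\begin{definition}
A number field $F$ is \emph{$p$-bounded} if $\rho(F_n)$ is bounded independently of $n$.
\end{definition}

Every layer $F_m$ of a $p$-bounded field is again $p$-bounded.

\begin{lemma}\label{Bounded}
Every abelian number field is $p$-bounded. If $M/F$ is a quadratic extension of totally real fields and $F$ is $p$-bounded, then so is $M$.
\end{lemma}

\begin{proof}
Let $F$ be abelian. The fields $F_n(i)$ are layers of the cyclotomic $\Z_p$-extension of the imaginary abelian field $F(i)$. For odd $p$, the $2$-parts of their class numbers are bounded by \cite{Was78}. For $p=2$, the $\mu$-invariant vanishes by \cite{FeW79}, so the $2$-ranks of their class groups are bounded \cite[Proposition 13.23]{Was97}. Composing the narrow Hilbert class field of $F_n$ with $F_n(i)$ shows that $\rho(F_n)\leq\rho(F_n(i))+1$. This proves the first claim.

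For the second, we may assume that $M\not\subseteq F_\infty$, so that $M_n=MF_n$ is quadratic over $F_n$. Let $S$ contain the primes below those ramified in $M/F$. The norm maps $M_n(S)^+$ to $F_n(S)^+$. By the exactness of
\[
F_n^\times/F_n^{\times2}\longrightarrow M_n^\times/M_n^{\times2}\xrightarrow{\ \mathrm{Nm}\ }F_n^\times/F_n^{\times2},
\]
each class in the kernel is represented by some $u\in F_n^\times$. This element is totally positive because $M_n$ is totally real. It has even valuation outside $S$ because $M_n/F_n$ is unramified there. Thus Lemma \ref{ClassGroup}(1) gives
\[
\rho(M_n)\leq\dim M_n(S)^+\leq2\dim F_n(S)^+\leq2\rho(F_n)+2s(F_n).\qedhere
\]
\end{proof}

\begin{lemma}\label{SmallSets}
Let $F$ be $p$-bounded, and let $\Sigma_n\subseteq F_n(S)$ be subsets. Suppose that one of the following holds.
\begin{itemize}
\item[(1)] $F$ is totally real and $\Sigma_n\subseteq F_n(S)^+$ for all $n$.
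\item[(2)] For the places $v\mid2$ of $F_n$, the image of $\Sigma_n$ in $G(F_{n,v})$ has size bounded independently of $n$ and $v$.
\end{itemize}
Then $\#\Sigma_n$ is bounded independently of $n$.
\end{lemma}

\begin{proof}
Both $\rho(F_n)$ and $s(F_n)$ are bounded, so the first case follows from Lemma \ref{ClassGroup}(1). In the second, the map $\Sigma_n\to\prod_{v\mid2}F_{n,v}^\times/F_{n,v}^{\times2}$ has image of bounded size. Its fibres have bounded size by Lemma \ref{ClassGroup}(2).
\end{proof}

We will also use a well-known consequence of Ribet's theorem.

\begin{lemma}\label{FiniteGen}
Let $A$ be an abelian variety over a number field $F$. If $A(F_\infty)\otimes\Q$ is finite-dimensional, then $A(F_\infty)$ is finitely generated.
\end{lemma}

\begin{proof}
The torsion subgroup of $A(F_\infty)$ is finite by \cite{Rib81}, say of order $t$. Choose $m$ such that $A(F_m)$ spans $A(F_\infty)\otimes\Q$. For $P\in A(F_\infty)$ and $\sigma\in\mathrm{Gal}(F_\infty/F_m)$, the point $\sigma P-P$ is torsion. Hence multiplication by $t$ maps $A(F_\infty)$ into $A(F_m)$, with finite kernel.
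\end{proof}

\subsection{Square classes over $2$-adic fields}
The next two lemmas verify condition (2) of Lemma \ref{SmallSets}. In each, the bound depends neither on the degree of $k$ nor on the quadratic twist. Put
\begin{equation}\label{hDef}
h_\mu(\tau)\coloneqq\tau^2+2(1+\mu)\tau+(1-\mu)^2=(\tau+1+\mu)^2-4\mu.
\end{equation}

\begin{lemma}\label{LocalUnram}
Let $k/\Q_2$ be a finite unramified extension with valuation $v$. Let $\mu,\delta\in k^\times$, and suppose that $v(\mu-1)\leq0$. As $(t,w)$ runs over the solutions in $k^\times\times k^\times$ of
\begin{equation}\label{IsogEq}
w^2=t\big(t^2+2\delta(1+\mu)t+\delta^2(1-\mu)^2\big),
\end{equation}
the class $[t]\in G(k)$ takes at most five values.
\end{lemma}

\begin{proof}
Write a bar for reduction modulo $2$. The map
\[
\iota:\OO_k/2\longrightarrow G(k),\qquad \bar z\longmapsto[1+2z],
\]
is a well-defined homomorphism. It is injective, because a square unit congruent to $1$ modulo $2$ is congruent to $1$ modulo $4$. This is where we use that $k$ is unramified.

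Replacing $(\mu,\delta)$ by $(\mu^{-1},\delta\mu)$ does not change \eqref{IsogEq}. We may therefore assume that $\mu\in\OO_k$ and that $1-\mu$ is a unit. Then $1+\mu$ is also a unit. The residue field is perfect, so $\mu=m^2+2n$ for some $m,n\in\OO_k$.

Given a solution, put $\tau=t/\delta$. The equation reads $w^2=t\delta^2h_\mu(\tau)$, so $[t]=[h_\mu(\tau)]$. If $v(\tau+1+\mu)\leq0$, then \eqref{hDef} shows that this class is trivial.

Otherwise $\tau+1+\mu=2(m+z)$ with $z\in\OO_k$. Then $\tau=u+2z$, where $u\coloneqq2m-1-\mu$ is a unit, and so
\begin{equation}\label{tClass}
[t]=[\delta u]\cdot\iota(\bar z/\bar u).
\end{equation}
It remains to show that $\bar z$ takes at most three nonzero values. If $\bar z\neq0$, then
\[
h_\mu(\tau)=4(z^2+2mz-2n)=4z^2\Big(1+2\Big(\frac mz-\frac n{z^2}\Big)\Big).
\]
Comparing with \eqref{tClass}, we obtain
\[
\iota\Big(\frac{\bar z}{\bar u}+\frac{\bar m}{\bar z}+\frac{\bar n}{\bar z^2}\Big)=[\delta u].
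\]
The class $[\delta u]$ has at most one preimage $\gamma$ under $\iota$, and $\bar z$ must be a root of the cubic $\bar u^{-1}Z^3+\gamma Z^2+\bar mZ+\bar n$.
\end{proof}

\begin{lemma}\label{LocalTight}
Let $k/\Q_2$ be any finite extension, and let $\kappa\in k^\times$. Let $\{c_j,d_j\}$, for $1\leq j\leq r$, be disjoint pairs of elements of $\overline{k}^\times$ which are permuted by $\mathrm{Gal}(\overline k/k)$ and satisfy $d_j/c_j\equiv1\pmod{16}$. As $(x,w)$ runs over the solutions in $k^\times\times k^\times$ of
\[
w^2=\kappa x\prod_{j=1}^r(x-c_j)(x-d_j),
\]
the class $[x]\in G(k)$ takes at most $r+1$ values.
\end{lemma}

\begin{proof}
Put $m_j=(c_j+d_j)/2$ and $e_j=(d_j-c_j)/2$, so that $m_j\neq0$ and $e_j/m_j\equiv0\pmod8$. For each $j$, the elements $x\in k$ with $x/m_j\equiv1\pmod4$ have at most one class in $G(k)$, since their ratios lie in $1+4\OO_k$. If $x$ satisfies none of these congruences, then $e_j/(x-m_j)\equiv0\pmod2$ for every $j$. In the identity
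\[
\prod_j(x-c_j)(x-d_j)=\Big(\prod_j(x-m_j)\Big)^2\cdot\prod_j\Big(1-\frac{e_j^2}{(x-m_j)^2}\Big),
\]
both products on the right lie in $k$ by Galois stability, and the second lies in $1+4\OO_k$. Hence $[x]=[\kappa]$.
\end{proof}

\section{Descent on twists of Legendre curves}\label{SectionDescent}

For a number field $F$ and elements $\mu\in F\setminus\{0,1\}$ and $\delta\in F^\times$, consider the $2$-isogenous elliptic curves
\begin{align*}
E_{\mu,\delta}&:\ w^2=x(x-\delta)(x-\delta\mu),\\
E'_{\mu,\delta}&:\ w^2=t\big(t^2+2\delta(1+\mu)t+\delta^2(1-\mu)^2\big).
\end{align*}
They are the quadratic twists by $\delta$ of $w^2=x(x-1)(x-\mu)$ and $w^2=th_\mu(t)$, respectively. Choose $S$ so that $\delta$, $\mu$ and $1-\mu$ are units outside $S$. Descent by $2$-isogeny \cite[\S X.4]{Sil09} provides homomorphisms
\[
\alpha_n:E_{\mu,\delta}(F_n)\longrightarrow F_n(S),\qquad\alpha_n':E'_{\mu,\delta}(F_n)\longrightarrow F_n(S),
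\]
which send a point outside the $2$-torsion to the class of its first coordinate. They satisfy
\begin{equation}\label{DescentBound}
\#\big(E_{\mu,\delta}(F_n)/2\big)\leq\#\mathrm{Im}(\alpha_n)\cdot\#\mathrm{Im}(\alpha_n').
\end{equation}
In each case below, one of the two images is controlled at the real places and the other at $2$.

\begin{proposition}\label{Legendre}
Let $F$ be totally real and $p$-bounded. Suppose that one of the following holds.
\begin{itemize}
\item[(1)] The prime $p$ is odd, $2$ is unramified in $F$, both $\mu$ and $\delta$ are totally positive, and $v(\mu-1)\leq0$ for every place $v\mid2$ of $F$.
\item[(2)] The number $\mu$ is rational, negative and congruent to $1$ modulo $16$, and $\delta\in F^\times$ is arbitrary.
\end{itemize}
Then $E_{\mu,\delta}(F_\infty)$ and $E'_{\mu,\delta}(F_\infty)$ are finitely generated.
\end{proposition}

\begin{proof}
Isogenous curves have the same rank. By \eqref{DescentBound} and Lemma \ref{FiniteGen}, it therefore suffices to bound the images of $\alpha_n$ and $\alpha_n'$ independently of $n$. We may ignore the $2$-torsion points, which contribute at most four classes to each image.

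In case (1), the roots $0,\delta,\delta\mu$ are non-negative at each real place. A real point of $E_{\mu,\delta}$ with $w\neq0$ therefore has $x>0$, and Lemma \ref{SmallSets}(1) bounds the image of $\alpha_n$. As $p$ is odd, $2$ is unramified in every $F_n$. Lemmas \ref{LocalUnram} and \ref{SmallSets}(2) then bound the image of $\alpha_n'$.

In case (2), the quadratic factor in the equation of $E'_{\mu,\delta}$ has totally negative discriminant $16\delta^2\mu$. A real point with $w\neq0$ therefore has $t>0$, and Lemma \ref{SmallSets}(1) bounds the image of $\alpha_n'$. Lemma \ref{LocalTight}, applied to the single pair $\{\delta,\delta\mu\}$, and Lemma \ref{SmallSets}(2) bound the image of $\alpha_n$.
\end{proof}

\section{Finiteness criteria}\label{SectionCriteria}

The three criteria in this section share one covering argument. Let $X$ be a smooth projective geometrically connected curve of genus at least $2$ over a number field $F$. Let $q\in F[t]$ be a separable cubic, and let $\psi\in F(X)$ be a non-constant function such that the divisor of $q(\psi)$ is divisible by $2$. Define
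\[
\Sigma_n\coloneqq\big\{q(\psi(P)):P\in X(F_n)\text{ is not a zero or pole of }q(\psi)\big\}\subseteq F_n^\times/F_n^{\times2}.
\]
For suitable $S$, the curve $X$ has a smooth proper model over $\OO_F[1/S]$ on which the divisor of $q(\psi)$ is still divisible by $2$. As in the Chevalley-Weil theorem, it follows that $\Sigma_n\subseteq F_n(S)$ for all $n$.

\begin{lemma}\label{Covering}
Suppose that $\#\Sigma_n$ is bounded. Suppose also that, for every $m$ and every $\delta\in F_m^\times$ representing a class in $\Sigma_m$, the elliptic curve $\delta w^2=q(t)$ has a finitely generated group of $F_\infty$-points. Then $X(F_\infty)$ is finite.
\end{lemma}

\begin{proof}
The images of the sets $\Sigma_n$ in $F_\infty^\times/F_\infty^{\times2}$ are increasing and of bounded size. Their union is therefore represented by finitely many elements $\delta_1,\dots,\delta_r$ as in the statement. For $P\in X(F_\infty)$ outside the divisor of $q(\psi)$, the value $\psi(P)$ is the $t$-coordinate of an $F_\infty$-point on one of the curves $\delta_iw^2=q(t)$. By finite generation, all these values lie in a single layer $F_m$. Each such $P$ then has degree at most $\deg\psi$ over $F_m$. Hence $X(F_\infty)=X(F_{m'})$ for some $m'$, and this set is finite by Faltings' theorem \cite{Fal83}.
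\end{proof}

\subsection{Case 1: Two gaps with rational endpoints}
Together with Lemma \ref{Bounded}, the following result gives Theorem \ref{ThmA}(1).

\begin{theorem}\label{RealCase}
Let $p$ be odd, and let $F$ be a totally real $p$-bounded field in which $2$ is unramified. Let $X$ be a hyperelliptic curve over $\Q$ of genus at least $2$, having two gaps with rational endpoints $\{a,b\}$ and $\{c,d\}$. If $\mu\coloneqq\mu(a,b;c,d)$ is not a $2$-adic unit, then $X(F_\infty)$ is finite.
\end{theorem}

\begin{proof}
Change the coordinate $x$ over $\Q$ so that $(a,b,c,d)=(0,\infty,1,\mu)$. A gap contains no branch point. The first gap is therefore the negative real axis, so $\mu>0$, and the second is the bounded interval between $1$ and $\mu$.

Take $\psi=x$ and $q(t)=t(t-1)(t-\mu)$. The divisor of $q(x)$ on $X$ is divisible by $2$, since $0,1,\mu,\infty$ are branch points. The polynomial $q$ is negative exactly on the two gaps, so $q(x)$ is positive at every real point of $X$ where it is finite and nonzero. Applying this to each real embedding of $F_n$ gives $\Sigma_n\subseteq F_n(S)^+$. By Lemma \ref{SmallSets}(1), $\#\Sigma_n$ is bounded.

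Since $\mu$ is not a $2$-adic unit, we have $v_2(\mu-1)\leq0$. Proposition \ref{Legendre}(1), applied over $F_m$, shows that $E_{\mu,\delta}(F_\infty)$ is finitely generated for every totally positive $\delta\in F_m$. Lemma \ref{Covering} completes the proof.
\end{proof}

\begin{remark}\label{KatoRemark}
Suppose that $F=\Q$, that $\rho(\Q_n)=0$ for all $n$, and that only one place of $\Q_\infty$ lies above each prime of $S$. Lemma \ref{ClassGroup}(1) then shows that $\Q_n(S)^+$ is generated by the primes in $S$. The twists that occur are thus defined over $\Q$, and Kato's theorem \cite{Kat04} can replace Proposition \ref{Legendre}. Under these hypotheses, the condition on $\mu$ can be dropped.
\end{remark}

\subsection{Case 2: Two pairs of conjugate branch points}
A pair of complex conjugate branch points can play the role of a gap. The curve $X$ need not have any rational Weierstrass point in this case.

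\begin{theorem}\label{ComplexCase}
Let $p$ be odd, and let $F$ be a totally real $p$-bounded field in which $2$ is unramified. Let $L=F(\sqrt{-D})$ with $D\in F$ totally positive. Let $X$ be a hyperelliptic curve $y^2=f(x)$ over $F$ of genus at least $2$, having four distinct branch points $a,\bar a,c,\bar c\in L$. Then $\mu\coloneqq\mu(a,\bar a;c,\bar c)$ lies in $F$. If $v(\mu-1)\leq0$ for every place $v\mid2$ of $F$, then $X(F_\infty)$ is finite.
\end{theorem}

\begin{proof}
By \eqref{CrossRatio}, $\mu=\mathrm{Nm}_{L/F}(c-\bar a)/\mathrm{Nm}_{L/F}(c-a)$ is a totally positive element of $F$. Define
\[
\xi\coloneqq\frac{(x-a)(c-\bar a)}{(x-\bar a)(c-a)}\in L(x),
\]
and let $\bar\xi$ be obtained by conjugating the coefficients. Then $\xi\bar\xi=\mu$. Put
\[
\tau\coloneqq\xi+\bar\xi-1-\mu=-(\xi-1)(\bar\xi-1)\in F(x),
\]
and write $\xi-\bar\xi=z\sqrt{-D}$ with $z\in F(x)^\times$. From \eqref{hDef} we get $h_\mu(\tau)=(\xi-\bar\xi)^2=-Dz^2$.

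Take $\psi=\tau$ and $q(t)=th_\mu(t)$, so that
\[
q(\tau)=Dz^2(\xi-1)(\bar\xi-1).
\]
The divisor of $(\xi-1)(\bar\xi-1)$ on $\PP^1$ is $(c)+(\bar c)-(a)-(\bar a)$, so the divisor of $q(\tau)$ on $X$ is divisible by $2$. At a point of $X(F_n)$, the value of $(\xi-1)(\bar\xi-1)$ is a norm from the CM field $LF_n$, and hence totally positive. Thus $\Sigma_n\subseteq F_n(S)^+$, and $\#\Sigma_n$ is bounded by Lemma \ref{SmallSets}(1). The twists that occur are the curves $E'_{\mu,\delta}$ with $\delta\in F_m$ totally positive. We conclude by Proposition \ref{Legendre}(1) and Lemma \ref{Covering}.
\end{proof}

\begin{corollary}\label{OddDisc}
Let $X$ be a hyperelliptic curve $y^2=f(x)$ over $\Q$ of genus at least $2$. Suppose $f$ is divisible by a monic $f_0\in\Z[x]$ with odd discriminant, abelian splitting field, and at least four non-real roots. Then $X(K_\infty)$ is finite for every odd $p$ and every real abelian field $K$ of odd conductor.
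\end{corollary}

\begin{proof}
Let $L$ be the splitting field of $f_0$ over $K$, and let $F$ be its maximal real subfield. Both are abelian and unramified at $2$, and $F$ is $p$-bounded by Lemma \ref{Bounded}. Choose distinct non-real roots $a,\bar a,c,\bar c$ of $f_0$. Their differences are units at every place above $2$, so $\mu-1$ is a unit there by \eqref{CrossRatio}. Now apply Theorem \ref{ComplexCase}, noting that $K_\infty\subseteq F_\infty$.
\end{proof}

\subsection{Case 3: Two interlacing tight pairs}
Over an imaginary field, positivity is no longer available to bound the set of twists. Tightness provides a substitute, and an auxiliary quadratic extension returns us to a totally real field.

\begin{theorem}\label{TightCase}
Let $X$ be a hyperelliptic curve over $\Q$ of genus $g\geq2$ with disjoint tight pairs $\{a,b\}$ and $\{c,d\}$. Suppose that $\mu\coloneqq\mu(a,b;c,d)$ is negative and congruent to $1$ modulo $16$. Then $X(K_\infty)$ is finite for every prime $p$ and every abelian number field $K$.
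\end{theorem}

\begin{proof}
Enlarging $K$, we may assume that $i\in K$. Choose the coordinate $x$ so that $(a,b,c,d)=(0,\infty,1,\mu)$, and take $\psi=x$ and $q(t)=t(t-1)(t-\mu)$.

Let $k$ be a completion of $K_n$ above $2$. As $\{a,b\}$ is tight, the equation of $X$ in the coordinate $x$ has the form in Lemma \ref{LocalTight}, with $r=g$. Thus $x$ takes at most $g+1$ classes in $G(k)$ on the non-Weierstrass points of $X(k)$. As $\{c,d\}$ is tight, the same holds for the coordinate $x'=(x-1)/(x-\mu)$. Since $q(x)=xx'(x-\mu)^2$, Lemmas \ref{Bounded} and \ref{SmallSets}(2) show that $\#\Sigma_n$ is bounded.

By Lemmas \ref{Covering} and \ref{FiniteGen}, it remains to show that $E_{\mu,\delta}(K_\infty)$ has finite rank for each $m$ and each $\delta\in K_m^\times$. Let $F$ be the maximal real subfield of $K_m$, so that $K_m=F(i)$. Choose a square root $r$ of the totally positive element $\delta\bar\delta\in F$, with the sign fixed so that $\delta+r\neq0$. The field $M\coloneqq F(r)$ is totally real, and it is $p$-bounded by Lemma \ref{Bounded}. The element $\beta\coloneqq\delta+\bar\delta+2r$ of $M$ satisfies
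\[
\delta\beta=(\delta+r)^2.
\]
Hence $N\coloneqq M(i,\sqrt\beta)$ contains $K_m(\sqrt\delta)$, and $E_{\mu,\delta}(K_\infty)$ embeds in $E_{\mu,1}(N_\infty)$.

Now decompose $E_{\mu,1}(N_\infty)\otimes\Q$ under the characters of $\mathrm{Gal}(N_\infty/M_\infty)$. Each eigenspace is isomorphic to $E_{\mu,\epsilon}(M_\infty)\otimes\Q$ for some $\epsilon\in\{\pm1,\pm\beta\}$. These spaces are finite-dimensional by Proposition \ref{Legendre}(2).
\end{proof}

\section{Densities and examples}\label{SectionExamples}

\subsection{Curves with rational Weierstrass points}
If all the branch points of $X$ are rational, then the $g+1$ gaps partition them into pairs. We call this the \emph{real pairing}. Theorem \ref{ThmA}(1) applies unless the real pairing has the property in the next lemma.

\begin{lemma}\label{Pairing}
A finite set $R\subset\PP^1(\Q_2)$ has at most one partition into pairs such that $\mu(a,b;c,d)$ is a $2$-adic unit for all distinct pairs $\{a,b\}$ and $\{c,d\}$.
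\end{lemma}

\begin{proof}
Join the two points of each pair by a geodesic in the Bruhat-Tits tree of $\mathrm{PGL}_2(\Q_2)$. The geodesics of $\{a,b\}$ and $\{c,d\}$ share exactly $|v_2(\mu(a,b;c,d))|$ edges, as one sees by taking $(a,b)=(0,\infty)$. For a partition as in the statement, no two geodesics share an edge. As the tree is trivalent, no two share a vertex. It follows that an edge lies on one of the geodesics if and only if it divides $R$ into two parts of odd size. The union of the geodesics thus depends only on $R$, and they are its connected components.
\end{proof}

\begin{theorem}\label{Density}
Let $g\geq2$.
\begin{itemize}
\item[(1)] For each $\mathbf{a}$, the curve $X_{\kappa,\mathbf{a}}$ satisfies condition (1) of Theorem \ref{ThmA} either for all $\kappa>0$ or for all $\kappa<0$.
\item[(2)] For fixed $\kappa$, the tuples for which that condition fails have upper density at most $1/(2g+1)!!$.
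\item[(3)] The lower density of the tuples satisfying the hypothesis of Theorem \ref{ThmB} tends to $1$ as $g\to\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
The real pairing depends only on $\mathbf{a}$ and the sign of $\kappa$, and the two signs give different pairings. Part (1) therefore follows from Lemma \ref{Pairing}.

Put $n=2g+2$, and choose $\mathbf{a}$ uniformly among the tuples with $\max_i|a_i|\leq H$. As $H\to\infty$, the ordering of the $a_i$ in $\R$ and the image of $\mathbf{a}$ in $\Z_2^n$ become independent. The first is uniformly distributed, and the second follows Haar measure. The $2$-adic conditions below are locally constant away from the diagonals, so we may compute densities in this limiting model. The real pairing is uniformly distributed over the $(2g+1)!!$ pairings of the indices, so (2) also follows from Lemma \ref{Pairing}.

For (3), choose $k$ with $n\leq2^k<2n$. Call a pair $\{a,b\}$ of entries \emph{isolated} if $a\equiv b\pmod{2^{k+3}}$ and no other entry is congruent to $a$ modulo $2^k$. For any two further entries $c,d$, we then have
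\[
v_2(c-d)\geq\min\{v_2(c-a),v_2(d-b)\},\qquad\max\{v_2(c-a),v_2(d-b)\}\leq k-1.
\]
By \eqref{CrossRatio}, $\mu(a,b;c,d)\equiv1\pmod{16}$. In particular, isolated pairs are tight. A cross-ratio is negative exactly when the two pairs interlace in $\PP^1(\R)$, so it suffices to find two isolated pairs that interlace.

Let $Z$ be the number of isolated pairs. A given pair is isolated with probability $\pi=2^{-k-3}(1-2^{-k})^{n-2}$, so $\mathbb{E}Z=\binom n2\pi\gg n$. Two distinct pairs with a common entry are never both isolated. Two disjoint pairs are both isolated with probability
\[
2^{-2k-6}(1-2^{-k})(1-2^{1-k})^{n-4}\leq\pi^2(1-2^{-k})^{-3}.
\]
Hence $\mathrm{Var}(Z)\leq\mathbb{E}Z+O\big((\mathbb{E}Z)^2/n\big)$. By Chebyshev's inequality, for each fixed $m$ we have $Z\geq m$ with probability tending to $1$.

Given the $2$-adic data and $m$ isolated pairs, the real ordering is still uniform. Of the $(2m-1)!!$ pairings of $2m$ points on a circle, exactly $\frac1{m+1}\binom{2m}m$ contain no two interlacing pairs. So no two of the chosen pairs interlace with probability $2^m/(m+1)!$. Letting $g\to\infty$ and then $m\to\infty$ proves (3).
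\end{proof}

\subsection{Examples}

\begin{example}
For $n\geq5$, the curve
\[
y^2=x(x+1)\cdots(x+n-1)
\]
has gaps $(-1,0)$ and $(-3,-2)$, and $\mu(0,-1;-2,-3)=3/4$. By Theorem \ref{ThmA}(1), it has finitely many points over $\Q_\infty$, and even over the maximal real subfield of $\Q(\zeta_{p^\infty})$, for every odd $p$.
\end{example}

\begin{example}
The same conclusion holds for every curve of genus at least $2$ of the form
\[
y^2=(x^4+x^3+x^2+x+1)\,h(x),
\]
where $h\in\Q[x]$ and the right-hand side is squarefree. The quartic has discriminant $125$ and splitting field $\Q(\zeta_5)$, so Theorem \ref{ThmA}(2) applies whatever the Galois group of $h$.
\end{example}

\begin{example}
For $\kappa\in\Q^\times$, consider the genus $2$ curve
\[
y^2=\kappa x(x-1)(x-4)(x-5)(4x-9).
\]
The cross-ratios
\[
\mu(0,4;1,5)=-15,\qquad\mu(0,4;\tfrac94,\infty)=-\tfrac79,\qquad\mu(1,5;\tfrac94,\infty)=-\tfrac{11}5
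\]
are all congruent to $1$ modulo $16$. Thus $\{0,4\}$ and $\{1,5\}$ are tight pairs satisfying the hypothesis of Theorem \ref{ThmB}. The curve has finitely many points over $\Q(\zeta_N,\zeta_{p^\infty})$ for every $N\geq1$ and every prime $p$.
\end{example}

\begin{example}\label{Excluded}
The curve
\[
y^2=x(x-1)(x-3)(x-6)(x-10)
\]
has real pairing $\{0,\infty\}$, $\{1,3\}$, $\{6,10\}$, with cross-ratios $3$, $5/3$ and $27/35$. All three are $2$-adic units, so this is the configuration left out by Theorem \ref{ThmA}. The theorem applies to every negative quadratic twist of the curve. For the curve itself, we can prove finiteness only under the hypotheses of Remark \ref{KatoRemark}.
\end{example}

\end{document}
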